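\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}\newcommand{\Db}{\mathcal D^b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Ku}{Ku}
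\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\low}{low}\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The noncommutative minimal model program\\ for Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Iritani's quantum cohomology central charge of a smooth Fano complete intersection $X\subset\PP^N$ of dimension at least three lifts to stability conditions on all of $\mathrm H^2(X,\C)$. Neither the quantum connection nor its fundamental solution is modified. The lift is geometric at large volume. Along every admissible ray into the irregular singularity it induces a mutation of the Kuznetsov decomposition, indexed by the eigenvalues of $c_1(X)\star$. For hypersurfaces, and more generally for pairwise coprime degrees, these rays are quasi-convergent.
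\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex Fano variety of dimension $n$. Iritani \cite{Ir} uses the canonical fundamental solution $\Phi^\tau_w$ of the quantum differential equation to define a homomorphism
\[
\cZ^\tau_w(E)=(2\pi w)^{n/2}\int_X\Phi^\tau_w\bigl(\widehat\Gamma_X\mathrm{Ch}(E)\bigr),\qquad \tau\in \mathrm H^2(X,\C).
\]
It is expected to be the central charge of a Bridgeland stability condition. For large $|w|$ this stability condition should be \emph{geometric}: all skyscraper sheaves should be stable of one phase. As $w\to0$, Halpern-Leistner's noncommutative minimal model program (NMMP) \cite{HL} predicts that it breaks $\Db(X)$ into semiorthogonal factors. We show that for complete intersections a single family has both properties.

\subsubsection*{The conjectures}
Karube, Robotis and Zuliani state these expectations in \cite[\S3.6]{KRZ}. Call $\varphi$ \emph{admissible} if the numbers $\Im(-e^{-i\varphi}\lambda)$ are distinct as $\lambda$ runs over the distinct eigenvalues of $c_1(X)\star_\tau$. Their Conjecture 2 has three parts.
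\begin{enumerate}
\item[(A)] The charge lifts to quasi-convergent paths along admissible rays $w=te^{i\varphi}$, and the resulting decomposition is indexed by the eigenvalues.
\item[(B)] Varying $\tau$ and $\varphi$ changes the decomposition by mutations.
\item[(C)] After an isomonodromic deformation, the paths start at geometric stability conditions.
\end{enumerate}
Their Conjecture 3 says that for a complete intersection the decomposition comes from Kuznetsov's.

The main results of \cite{KRZ} give (A)--(C) for quadrics and Grassmannians, using a deformation outside $\mathrm H^2$. For cubic threefolds and fourfolds they treat (A), and reach the geometric region only after changing the fundamental solution. Parts (B) and (C) are left open there.

\subsubsection*{Overview}
We do not glue a stability condition for each value of the parameter. Instead we use the fact that the support property obeys a maximum principle. It yields a Hartogs theorem and a Schwarz lemma for holomorphic families of stability conditions (\S\ref{S:families}). The Schwarz lemma controls any such family near an irregular singular point (\S\ref{S:irregular}).

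The Hartogs theorem needs a second parameter. To pass from $\PP^{n-1}$ to $\PP^n$ we use the blow-up of $\PP^n$ at a point. To pass from $Y$ to a hypersurface $X\subset Y$ we use the square root stack of $(Y,X)$. In each case we construct the lift by hand only along the boundaries of a family of holomorphic curves, fill in the curves, and recover the new variety as a limit (\S\ref{S:verification}).

\subsubsection*{Results}
Let $X\subset\PP^N$ be a smooth Fano complete intersection of dimension $n\ge3$, multidegree $(d_1,\dots,d_c)$ and index $r$. Identify $\mathrm H^2(X,\C)$ with $\C$ by the hyperplane class.

\begin{introthm}\label{A}
There is a holomorphic map $\sigma:\mathrm H^2(X,\C)\to\Stab(X)$ such that $\sigma^\tau_w:=\sigma_{\tau-r\log w}$ has central charge $\cZ^\tau_w$ for all $\tau$ and $\log w$. The support property holds for the full numerical Grothendieck group. Translation by $2\pi i$ corresponds to tensoring with $\cO(-1)$, and $\sigma_\tau$ is geometric for $\Re\tau\ll0$.
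\end{introthm}

\begin{introthm}\label{B}
For every $\tau$ and every admissible $\varphi$ there is a semiorthogonal decomposition $\Db(X)=\langle\cD_\lambda\rangle$, indexed by the eigenvalues of $c_1(X)\star_\tau$ and ordered by $\Im(-e^{-i\varphi}\lambda)$, with the following properties. For $w=te^{i\varphi}$ and $t$ small, every $\sigma^\tau_w$-stable object lies in one of the factors. Every $0\ne E\in\cD_\lambda$ satisfies
\[
\log m(E)+i\pi\phi^\pm(E)=-\lambda/w+o(1/t).
\]
The decomposition is a mutation of $\langle\Ku(X),\cO,\dots,\cO(r-1)\rangle$.
\end{introthm}

\begin{introthm}\label{C}
If the $d_i$ are pairwise coprime, for instance if $X$ is a hypersurface, then the paths in Theorem \ref{B} are quasi-convergent. A limit semistable $E\in\cD_\lambda$ satisfies $\cZ^\tau_w(E)\sim C_E\,w^be^{-\lambda/w}$ with $C_E\neq0$. Here $b=n/2$ on the exceptional factors, and $b=rj/d_i$ for some $i$ and some $0<j<d_i$ on the residual factor.
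\end{introthm}

Thus Conjectures 2 and 3 of \cite{KRZ} hold for all smooth Fano hypersurfaces of dimension at least three, and no deformation is needed in (C). One correction is necessary. Part (A) predicts $b=n/2$ on every factor, and this fails for $\tau\in\mathrm H^2$: on the residual factor of a cubic threefold, $b\in\{2/3,4/3\}$.

We fall short of the full conjecture in two ways. We do not treat Fano varieties other than complete intersections, and in particular not general Grassmannians. If two degrees have a common factor, we obtain Theorems \ref{A} and \ref{B} but not quasi-convergence inside the residual factor.

\subsubsection*{Related work}
Halpern-Leistner \cite[\S3]{HL} proved the global statement for $\PP^1$ using Bessel functions, and Zuliani \cite{Zu} constructed paths for $\PP^n$. The cohomological counterpart of Theorem \ref{B} is due to Galkin--Golyshev--Iritani \cite{GGI} and Sanda--Shamoto \cite{SS}. Li \cite{Li2} proved that every smooth projective variety has stability conditions; see also \cite{LLL}. Aravena--Liu--Tevelev \cite{ALT} constructed Gepner stability conditions on $\Ku(X)$ for all Fano hypersurfaces, and Wu \cite{Wu} treated several families. These papers work at one end of the family in Theorem \ref{A}, and we do not use their existence theorems.

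We do borrow several ideas. The monotonicity of phases under twisting and its use with Polishchuk's restriction theorem come from Li \cite{Li1,Li2}. Our gluing is a case of Collins--Polishchuk's \cite{CP}. The passage from a mass--Hom bound to full support is Cheng's argument, as recalled in \cite[\S2]{ALT}. On the analytic side we adapt the continuity principle behind Bochner's tube theorem, and Brody--Zalcman rescaling.

\section*{Notation and conventions}
We write $\phi^\pm(E)$ and $m(E)$ for the extreme phases and the mass of $E$. The \emph{stable factors} of $E$ are the Jordan--H\"older factors of its Harder--Narasimhan (HN) factors. We put $m_s(E)=\sum|Z(E_a)|e^{s\pi\phi(E_a)}$, summed over the HN factors. In $\langle\cA,\cB\rangle$ we have $\Hom(\cB,\cA)=0$. All functors are derived. The letters $c,C$ denote positive constants which may change from line to line.

\section{Construction of some holomorphic families of stability conditions}\label{S:families}

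\subsection{Bridgeland stability conditions}
Fix a triangulated category $\cD$ and a surjection $v:K_0(\cD)\to\Lambda$ onto a lattice. Stability conditions satisfy the support property for $v$. A \emph{lift} of a family of central charges is a continuous family of stability conditions with those charges. For a linear map $W$ on $\Lambda$ put
\[
\|W\|_\sigma=\sup_{E\neq0}|W(E)|/m(E).
\]
It suffices to take stable $E$ in the supremum. Let $\dist(\sigma,\sigma')$ be the supremum over $E$ of the changes in $\pi\phi^\pm(E)$ and $\log m(E)$. We use the following standard facts.

\begin{enumerate}
\item[(S1)] \cite[\S\S6--8]{Br} Lifts of paths are unique and depend continuously on parameters. Along a piecewise analytic path, $\dist\le\int\|\dot Z\|_\sigma$, and $\pi\phi^\pm$ moves with speed at most $\sup|\Im(\dot Z(E)/Z(E))|$ over semistable $E$. A lift on $[0,1)$ with $\|\dot Z\|_\sigma$ bounded extends to $[0,1]$. If $\|W-Z\|_\sigma=\eps$ is below an absolute constant, there is a stability condition with charge $W$ at distance $O(\eps)$, the \emph{small deformation}.
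\item[(S2)] \cite[Lem.~6.4]{Br} Two stability conditions with the same charge coincide if their phases differ by less than a constant smaller than $1$.
\item[(S3)] \cite[\S9]{BrK3} Stability of an object is an open condition. On a compact set, the stable factors of objects of bounded mass have finitely many classes. The HN filtration of an object is refined at nearby points, and it is piecewise constant along analytic paths.
\item[(S4)] \cite[Prop.~3.3]{Ik} Each $m_s$ is subadditive in exact triangles.
\end{enumerate}

A thick subcategory is \emph{compatible} with $\sigma$ if it contains the HN factors of its objects. Then $\sigma$ restricts to it. By (S3), compatibility is a closed condition on $\sigma$. An exact functor $p$ to a category with a slicing $\cP'$ has \emph{amplitude} $[a,b]$ if $p\cP(\phi)\subset\cP'[\phi+a,\phi+b]$ for all $\phi$.

\begin{lem}\label{L:amp}
If $b-a\le1$, then $\ker p$ is compatible with $\sigma$. If $b-a<1$, it is compatible with all nearby stability conditions.
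\end{lem}
\begin{proof}
Let $F'\to F\to F''$ be the truncation of $F\in\ker p$ at a phase $\phi$. The phases of $pF''\cong pF'[1]$ are at most $\phi+b$ and greater than $\phi+a+1$. So this object vanishes. A small change of $\sigma$ changes the amplitude only slightly.
\end{proof}

Let $\cD=\langle\cA,\cB\rangle$ with $\Lambda=v(\cA)\oplus v(\cB)$. Stability conditions on $\cA$ and $\cB$ have \emph{gap} $\gamma$ if $\Hom(\cP_\cA(\phi),\cP_\cB(\psi))=0$ whenever $\psi<\phi+\gamma$.

\begin{lem}\label{L:split}
\begin{enumerate}
\item If $\gamma>1$, then $\cP(\phi)=\cP_\cA(\phi)\oplus\cP_\cB(\phi)$ defines a stability condition, which we call \emph{split}. The mass of an object is the sum of the masses of its two components. A path which starts there and stays within distance $(\gamma-1)/2$ consists of split stability conditions.
\item Let $\cD=\Db(M)$ with $M$ smooth and projective, and let $G_\cA,G_\cB$ be split generators of the factors. There is $C$ such that every $\sigma$ with $\gamma:=\phi^-(G_\cB)-\phi^+(G_\cA)-C>1$ is split with gap $\gamma$.
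\end{enumerate}
\end{lem}
\begin{proof}
(1) Filter the two components of an object by their HN filtrations. The gap lets us move each $\cA$-factor past every $\cB$-factor of no larger phase, which gives HN filtrations. Along the path, being split is open by (S1) and closed because compatibility is closed. The gap stays above $1$ by the distance bound.

(2) Let $\low(E,F)$ be the least $k$ with $\Hom(E,F[k])\ne0$, and put $G=G_\cA\oplus G_\cB$. The diagonal is split generated by $G^\vee\boxtimes G$, so $\low(E,F)\ge\low(E,G)+\low(G,F)-C$. Projecting $G$ to the admissible subcategories $\cA$ and $\cB$ gives, for $A\in\cA$ and $B\in\cB$,
\[
\low(A,B)\ge\low(A,G_\cA)+\low(G_\cB,B)-C .
\]
Let $B\to E\to A$ be the decomposition of a stable $E$. Then $\low(A,G_\cA)=\low(E,G_\cA)\ge\phi(E)-\phi^+(G_\cA)$, and likewise $\low(G_\cB,B)\ge\phi^-(G_\cB)-\phi(E)$. So the triangle splits, and $E$ lies in $\cA$ or $\cB$. The same inequality, applied to semistable $A$ and $B$, gives the gap. Reordering stable factors as in (1) shows that $\sigma$ is split.
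\end{proof}

\subsection{The maximum principle}
Let $\sigma_\tau$ be a holomorphic family on a plane domain. Let $\Phi_\tau:\Lambda\to\C^k$ depend holomorphically on $\tau$, and put $x_E=\Phi(E)/Z(E)$.

\begin{lem}\label{L:comp}
Let $K$ be compact, $\psi:\C^k\to\mathbf R$ convex and $\beta:K\to\mathbf R$ continuous. Assume:
\begin{enumerate}
\item $\psi(x_E)\le\beta$ for all $E$ semistable at a point of $\partial K$;
\item if $E$ is stable at an interior point where $\psi(x_E)>\beta$, then $\psi(x_E)-\beta$ is strictly subharmonic near that point.
\end{enumerate}
Then $\psi(x_E)\le\beta$ for all $E$ semistable at a point of $K$.
\end{lem}
\begin{proof}
Suppose not, and let $m_0>0$ bound masses on $K$ from below. For small $\eps>0$ the function
\[
\psi(x_E(\tau))-\beta(\tau)-\eps\log(|Z_\tau(E)|/m_0)
\]
of pairs $(\tau,E)$, with $E$ semistable at $\tau$, takes a positive value. The $x_E$ are bounded by the support property, so only objects of bounded mass give positive values. By (S3) the maximum is attained, necessarily at an interior point.

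At the maximum $E$ is stable. Otherwise $x_E$ would be a convex combination of the values at its stable factors, which have smaller mass, and one of these would do better. So $E$ stays stable nearby. As $\log|Z_\tau(E)|$ is harmonic, this contradicts (2).
\end{proof}

The proof also applies on a vertical strip, if a vertical translation acts on the data through an autoequivalence. We call this the \emph{periodic} case.

\begin{cor}[Hartogs extension]\label{C:hartogs}
Let $B$ be a closed disc or a periodic closed strip, and let $Z_{c,\tau}$ be holomorphic on a neighbourhood of $\C\times B$. A lift on
\[
(\{\Re c\le c_0\}\times B)\cup(\{\Re c\le c_1\}\times\partial B)
\]
extends to $\{\Re c\le c_1\}\times B$.
\end{cor}
\begin{proof}
Increase $\Re c$. Existence of a lift on $\{c\}\times B$ is open by compactness. Apply Lemma \ref{L:comp} with $\Phi=\partial_cZ$, $\psi=|x|^2$, and $\beta$ a constant plus a small strictly superharmonic function. It shows that $\|\partial_cZ\|$ on $B$ is bounded by its values on $\partial B$. So existence is closed by (S1).
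\end{proof}

We will use the peak functions $\varpi_\delta(z)=2\delta/(\delta+1-z)$ on $|z|\le1$. They satisfy $\Re\varpi_\delta\ge0$ everywhere, $\Re\varpi_\delta\ge1$ where $|1-z|\le\delta$, and $|\varpi_\delta|\le4\delta$ where $|z|\le1/2$.

\begin{lem}[Schwarz lemma]\label{L:schwarz}
Let $\sigma_\tau$ and $W_\tau:\Lambda\to\C$ be holomorphic on the disc $|\tau-\tau_0|<\varrho$, with $\|W\|\le1$. Suppose that whenever $E$ is stable at $\tau$,
\[
|W^{(M)}(E)|\le\omega^M|Z(E)|+\sum_{k<M}\omega^{M-k}|W^{(k)}(E)| .
\]
Then $\|W^{(k)}\|\le C_M(\omega+1/\varrho)^k$ at $\tau_0$, for all $k\le M$.
\end{lem}
\begin{proof}
We may assume $M\ge2$ and consider only $k<M$. Put $g=\max_{0<k<M}\|W^{(k)}\|^{1/k}$. Suppose $g(\tau_0)\ge4L(\omega+1/\varrho)$ with $L$ large.

Whenever the disc of radius $L/g$ about the current point contains a point at which $g$ is more than twice as large, move there. We travel at most $\varrho/2$, so the process stops. After translating and rescaling, we have $g(0)=1$, $g\le2$ on $|\tau|\le L$, and $\omega\le1/L$.

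For stable $E$ put $x_k=W^{(k)}(E)/Z(E)$. Then $|x_0|\le1$, the other $x_k$ are bounded, $x_M=O(1/L)$, and $x_k'=x_{k+1}-(Z'/Z)x_k$. Let $\psi=\frac14|x_0|^2+\sum_{0<k<M}|x_k|^2$. If $\psi>\frac12$, then $x$ stays a definite distance from the only eigenline of the shift operator. So $|x'|\ge c$ whatever the value of $Z'/Z$, and $\Delta\psi\ge c$. For large $L$, Lemma \ref{L:comp} with $\beta=\frac12+C|\tau|^2/L^2$ gives $\psi\le\frac12$ at $0$. This contradicts $g(0)=1$.
\end{proof}

Unless we say otherwise, we apply the lemma with $W=Z$.

\begin{cor}\label{C:limit}
Let $Z_t\to Z$ locally uniformly on a domain $U\subset\C$ as $t\to\infty$, and suppose the $Z_t$ have lifts $\sigma_t$ depending continuously on $t$. Suppose $Z,Z',\dots,Z^{(M-1)}$ form a basis of $\Hom(\Lambda,\C)$ at every point. Then $\sigma_t$ converges locally uniformly to a lift of $Z$.
\end{cor}
\begin{proof}
On compact subsets, $Z_t$ satisfies a monic equation of order $M$ with uniformly bounded coefficients. Lemma \ref{L:schwarz} gives the support property with a uniform constant, so $\|Z-Z_t\|_{\sigma_t}\to0$. The small deformation with charge $Z$ is locally constant in $t$.
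\end{proof}

\subsection{Large volume}
Let $H$ be a globally generated line bundle on a smooth projective variety $Y$. Suppose that tensoring by $H$ changes $\phi^\pm$ by at most $1/2$. By a Koszul complex, $E\otimes H^{-1}$ is an iterated extension of the objects $E\otimes H^k[-k]$ with $k\ge0$. This and its dual give
\begin{equation}\label{E:bayer}
\phi^\pm(E\otimes H^{-1})\le\phi^\pm(E).
\end{equation}
Let $i:X\to Y$ be a smooth divisor of $L=H^d$, and suppose that $L$ changes phases by at most a constant smaller than $1$. Then the objects $F$ with $i_*F\in\cP(\phi)$ and the charge $Z\circ i_*$ form a stability condition on $X$, the \emph{restriction} \cite[Cor.~2.2.2]{Po}, \cite[\S6]{Li1}. By \eqref{E:bayer}, the functors $i^*$ and $i^*(-)\otimes L$ have amplitude $[0,1]$.

A family is \emph{equivariant} for $H$ if the charge and phases of $E$ at $\tau-2\pi i$ are those of $E\otimes H$ at $\tau$.

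\begin{lem}\label{L:LV}
Let $M\ge2$, and let $Z_\tau$ be entire with an $H$-equivariant lift on the line $\Re\tau=x_0$. Suppose that at each $\tau_0$ on this line
\[
\|Z^{(k)}_{\tau_0}\|_{\sigma_{\tau_0}}\le\eps^k\quad(k<M),\qquad \|Z^{(M)}_{\tau_0-s}\|_{\sigma_{\tau_0}}\le\eps^Me^{-s/2}\quad(s\ge0).
\]
If $\eps$ is small in terms of $M$, the lift extends to $\Re\tau\le x_0$.
\end{lem}
\begin{proof}
Put $b(s)=(\eps^{-1}+s)^{-1}$. Assume that the lift exists on $\Re\tau=x_0-s$ for $s\le s_1$, with $\|Z^{(k)}\|\le(Kb(s))^k$ for $1\le k\le M$. We show that if $K^2\eps$ is small, the same bound holds at $s_1$ with a constant $C_M$ in place of $K$. Taking $K>C_M$, the lemma then follows from (S1).

By (S1), $H$ changes phases by at most $2K\eps$. So \eqref{E:bayer} gives $\Im(Z_{\tau+2\pi i}(E)/Z_\tau(E))\le0$ for semistable $E$. By Taylor's formula, $\Re(Z'(E)/Z(E))\le C(Kb)^2$. Since $\int b^2\le\eps$, masses drop by at most a factor $2$ as $s$ increases. In particular $\|Z^{(M)}\|\le2\eps^Me^{-s/2}$.

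If $s_1\le2/\eps$, Taylor expansion from $s=0$ gives the claim. Otherwise apply Lemma \ref{L:schwarz} on discs of radius $s_1/4$ centred at $s=s_1/2$. There it gives $\|Z^{(k)}\|\le Cs_1^{-k}$, and we expand from there to $s_1$.
\end{proof}

\subsection{Gluing on a $\PP^1$-bundle}
Let $L$ be a line bundle on $Y$ and $V=\cO\oplus L$. Let $\rho:M\to Y$ be the $\PP^1$-bundle with $\rho_*\cO(H)=V$. Put
\[
\iota_kF=\rho^*F(kH),\qquad \cA_k=\operatorname{im}\iota_k,\qquad p_kE=\rho_*E(-(k+1)H).
\]
Then $\ker p_k=\cA_k$. The functor $p_k$ is right adjoint to $\iota_{k+1}$, and $p_k\otimes L[1]$ is left adjoint to $\iota_{k-1}$. There are triangles
\begin{equation}\label{E:euler}
\iota_{k-1}(F\otimes L)\to\iota_k(F\otimes V)\to\iota_{k+1}F,\qquad \iota_{k+1}p_kE\to E\to\iota_k(p_{k+1}E\otimes L)[1].
\end{equation}
Let $\sigma_Y$ be a stability condition such that tensoring by $L$ moves $\sigma_Y$ by at most $\eps$, and moves $Z_Y$ by at most $\eps$ in norm. Define $Z^\zeta$ on $M$ by $Z^\zeta\iota_0=Z_Y$ and $Z^\zeta\iota_1=e^\zeta Z_Y$. Put $z_k=1+k(e^\zeta-1)$. For $0<\Im\zeta<\pi$, the phases $\phi_k=\arg(z_k)/\pi$, with $\phi_0=0$, increase with $k$ through an interval of length one.

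\begin{prop}\label{P:P1}
Fix $\delta>0$. For small $\eps$, the charge $Z^\zeta$ has a lift on $\Im\zeta\ge\delta$ which is split for $\Im\zeta\ge2\pi$ and satisfies
\begin{equation}\label{E:P1mass}
m_Y(p_1E)+|e^\zeta|\,m_Y(p_0E)\le C\,m(E).
\end{equation}
For $|\zeta|\le1/\delta$, $\Im\zeta\le\pi/2$ and $|k|\le2$, the functor $\iota_k$ shifts phases by $\phi_k+O(\eps)$. All constants, including the bound on $\eps$, depend only on $\delta$.
\end{prop}
\begin{proof}
By \eqref{E:euler}, $Z^\zeta\iota_k=z_kZ_Y+O(\eps(1+|z_1|))$. Call an interval of integers $I=[a,b]\supset\{0,1\}$ \emph{good} if, for each $k\in I$, the lift restricts on $\cA_k$ to the small deformation of $z_k\sigma_Y$.

\textbf{Step 1: continuation.} Consider a path along which, for some $c>0$, the indices in $I$ satisfy
\[
c\le\phi_{k+1}-\phi_k\le1+2\eps,\qquad c\le|z_{k+1}/z_{k-1}|\le c^{-1},\qquad \phi_b-\phi_a\ge\tfrac35 .
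\]
We claim that if $I$ is good at the start, then the path lifts, $I$ stays good, and \eqref{E:P1mass} holds.

Suppose $I$ is good. By adjunction, $p_k$ has amplitude $[-1-\phi_{k-1},-\phi_{k+1}]$ up to $O(\eps)$. At the ends of $I$, the first triangle in \eqref{E:euler} gives the same with $\phi_{a-1}$ and $\phi_{b+1}$ replaced by $\phi_a$ and $\phi_b$. These amplitudes have length less than one, so goodness is open by Lemma \ref{L:amp}. It is also closed.

Let $E$ be semistable of phase $0$ and put $w_k=Z_Y(p_kE)$. Then $m_Y(p_kE)\le C|w_k|$, and
\[
Z^\zeta(E)=z_{k+1}w_k-z_kw_{k+1}+O(\eps N_k),\qquad N_k:=|z_{k+1}w_k|+|z_kw_{k+1}| .
\]
Suppose one ratio $N_k/|Z^\zeta(E)|$ is large. Then the two terms nearly cancel, so the neighbouring ratios are large too, and hence all of them are. The numbers $\chi_k=\arg(w_k)/\pi-\phi_k$ then nearly agree modulo $2$. Both $\chi_k$ and $\chi_{k+1}$ lie in $[-1,0]-\phi_k-\phi_{k+1}$ up to $O(\eps)$, so they nearly agree as real numbers. But $\chi_a\ge-1-2\phi_a$ and $\chi_b\le-2\phi_b$ up to $O(\eps)$. This contradicts $\phi_b-\phi_a\ge\frac35$.

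So $N_0\le C|Z^\zeta(E)|$, which gives \eqref{E:P1mass}. It also bounds $\|\partial_\zeta Z^\zeta\|$, and (S1) proves the claim.

\textbf{Step 2: a starting point.} The gap between $\cA_0$ and $\cA_1$ is $\Im\zeta/\pi-\eps$. So Lemma \ref{L:split} and Step 1 with $I=\{0,1\}$ give the lift on $\Im\zeta\ge2\pi/3$. Fix $K$, and take $\eps\ll\delta_1\ll1/K$. We show that $[-K,K]$ is good at $\zeta_*=i(\pi-\delta_1)$.

There the lift is within $O(\delta_1)$ of a split one. So up to $O(\delta_1)$, the functors $p_0$ and $p_1$ lower phases by one. Let $2\le k\le K+1$. Up to $O(\delta_1)$, the functor $\iota_k$ raises phases by one and $p_k$ has amplitude $[-2,-1]$.

Let $F$ be semistable of phase $0$, and let $E'\to\iota_kF\to E''$ split off the top HN factor. Put $w_j=Z_Y(p_jE')$. In what follows, errors are $O(\eps|Z^\zeta(E')|)$.
\begin{itemize}
\item For $j=0,1$, the phases of $p_jE'$ are $O(\delta_1)$. The triangle $p_jE''[-1]\to p_jE'\to p_j\iota_kF$ bounds them above by $O(\eps)$. So $\Im w_j\le0$ up to error.
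\item The phases of $p_kE'\cong p_kE''[-1]$ are close to $-1$. So $\Re w_k\le0$.
\end{itemize}
Up to error, $w_j$ is an affine function of $j$. Put $z=1/(1-z_1)$, which is close to $\frac12$, and write $1/(k-z)=\alpha+i\beta$, so that $\alpha,\beta>0$. Then $Z^\zeta(E')/z_k=w_k/(k-z)-(w_1-w_0)$ up to error. Its imaginary part is $\alpha\Im w_{k-1/\alpha}+\beta\Re w_k$. This is nonpositive up to error, because $k-1/\alpha\in[0,1]$. Hence $\phi^+(\iota_kF)\le\phi_k+O(\eps)$.

The same computation applies to the bottom factor, and to $k\le-1$. So $\iota_k$ shifts phases by $\phi_k+O(\eps)$ for $|k|\le K+1$. Now $p_k$ has amplitude of length less than one for $|k|\le K$, and Lemma \ref{L:amp} and (S2) show that $[-K,K]$ is good.

\textbf{Step 3: covering the half-plane.} Choose $R$ large. Then choose $K$ so that $\phi_K-\phi_{-K}\ge\frac35$ for $|\Re\zeta|\le R$ and $\delta\le\Im\zeta<\pi$. Step 1 lifts the part of this rectangle below $\zeta_*$. The half-strips $\delta\le\Im\zeta\le3\pi/4$ with $\Re\zeta\ge R$ and with $\Re\zeta\le-R$ lift using $I=[-1,1]$ and $I=[0,2]$ respectively. The overlaps are connected, so the lifts agree.
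\end{proof}

\subsection{Gluing on a root stack}
Let $i:X\to Y$ be a smooth divisor of $L=H^d$. Let $\pi:\cY\to Y$ be the square root stack along $X$, with its line bundle $\cM$, so that $\cM^2=\pi^*L$. Let $\kappa_+:\Db(X)\to\Db(\cY)$ be pullback to the gerbe over $X$ followed by pushforward, and put $\kappa_-=\cM^{-1}\otimes\kappa_+$. Write $\cA$ and $\cK_\pm$ for the images of $\pi^*$ and $\kappa_\pm$. Then
\[
\Db(\cY)=\langle\cK_-,\cA\rangle=\langle\cA,\cK_+\rangle
\]
by \cite{IU}. Put $\pi_!=\pi_*(\cM\otimes-)$, and let $p$ be the left adjoint of $\kappa_-$. We have
\[
\cM^{-1}\pi^*\dashv\pi_!\dashv\pi^*\dashv\pi_*\dashv\cM\pi^*,\qquad \kappa_+\dashv p[-1].
\]
The kernels of $p,\pi_*,\pi_!$ are $\cA,\cK_-,\cK_+$. There are triangles
\begin{gather*}
\kappa_-F\to\pi^*i_*F\to\kappa_+F,\qquad \pi_*E\to\pi_!E\to i_*pE,\\
\cM\pi^*G\to\pi^*(G\otimes L)\to\kappa_+(i^*G\otimes L),\qquad \pi^*(G\otimes L^{-1})\to\cM^{-1}\pi^*G\to\kappa_-i^*G .
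\end{gather*}
Let $\sigma_Y$ be such that $H$ and $L$ change phases by at most $\eps$, and let $\sigma_X$ be its restriction. Put $z_+=e^\zeta$, $z_-=1-z_+$, and
\[
Z^\zeta=z_+Z_Y\pi_*+z_-Z_Y\pi_!=Z_Y\pi_!-z_+Z_Xp .
\]
Let $S_\delta$ be the half-plane $\Im\zeta\ge0$ with the set $\{\Im\zeta<\delta,\ \Re\zeta>-\delta\}$ removed.

\begin{prop}\label{P:root}
Fix a small $\delta>0$. For small $\eps$, the charge $Z^\zeta$ has a lift on $S_\delta$ which is split along $\langle\cA,\cK_+\rangle$ for $\Im\zeta>\pi$ and satisfies
\begin{equation}\label{E:rootmass}
m_Y(\pi_!E)+|z_+|\,m_X(pE)\le C\,m(E).
\end{equation}
At $\zeta=-\log2$, the functors $\pi_*$ and $\pi_!$ have amplitude $[-\eps,\eps]$. The constants depend only on $\delta$. The same holds for $\langle\cK_-,\cA\rangle$ and $\Im\log z_-\le0$, with the roles of $\pm$ and of $\pi_*,\pi_!$ exchanged.
\end{prop}
\begin{proof}
Put $\phi_\pm=\arg(z_\pm)/\pi$. The gap between $\cA$ and $\cK_+$ is $\phi_+$. So the lift is split for $\phi_+>1$, and it extends to $\phi_+=1$ by (S1).

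Now let $0<\phi_+\le1$, so that $\phi_-\le0$. Suppose the three subcategories are compatible and carry $\sigma_Y$ and $z_\pm\sigma_X$. The adjunctions and the last two triangles give the amplitudes
\[
\pi_*:\ [-\max(\eps,\phi_+),0],\qquad \pi_!:\ [0,\max(\eps,-\phi_-)],\qquad p:\ [-\phi_-,1-\phi_+].
\]
The first of these uses only $\cA$ and $\cK_+$. At $\phi_+=1$, the functors $p$ and $\pi_!$ have amplitude $[0,0]$, so $\cA$ and $\cK_+$ remain compatible nearby. Lemma \ref{L:amp} for $\pi_*$ then makes $\cK_-$ compatible for $\phi_+\le1$ near $1$. It carries $z_-\sigma_X$, because it does so at $\phi_+=1$ by the first triangle. For $0<\phi_+<1$ all three amplitudes have length less than one. So compatibility is open as well as closed.

It remains to prove \eqref{E:rootmass} for semistable $E$. Then (S1) continues the lift down to $\Im\zeta=0$. Put $c=\delta/2\pi$.

If $\phi_+-\phi_-\le1-c$, the first formula for $Z^\zeta(E)$ is a sum of vectors with phases in an interval of length at most $1-c+2\eps$. So $|z_+|m_Y(\pi_*E)+|z_-|m_Y(\pi_!E)\le C|Z^\zeta(E)|$. In our region $1+|z_+|\le C|z_-|$, and $m_X(pE)\le m_Y(\pi_*E)+m_Y(\pi_!E)$ by (S4). This gives \eqref{E:rootmass}.

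Otherwise $\phi_+\ge2c$, since $\phi_+<2c$ would force $|z_+|<1$ and $-\phi_-<\frac12$. The second formula is then a sum of vectors with phases in $\phi(E)+[-c,1-2c]$, and \eqref{E:rootmass} follows directly. The proof of the last assertion is symmetric.
\end{proof}

\section{Noncommutative minimal model program at an irregular singularity}\label{S:irregular}

\subsection{Quantum cohomology central charges}\label{SS:QC}
Let $X\subset\PP^N$ be a smooth complete intersection of dimension $n$ and degrees $d_i\ge2$, with $r=N+1-\sum d_i\ge1$. We allow $X=\PP^n$ for any $n\ge1$. Let $\Lambda$ be the lattice of Hilbert polynomials, so that the classes $\cO(k)$ span $\Lambda_\Q$. Put
\begin{equation}\label{E:charge}
G_X(s)=\frac{\Gamma(s)^{N+1}}{\prod_i\Gamma(d_is)},\qquad f_X(\tau)=\sum_{m\ge0}\Res_{s=-m}G_X(s)e^{-\tau s},\qquad Z^X_\tau(\cO(k))=f_X(\tau-2\pi ik).
\end{equation}
The poles have order $n+1$, so $Z^X_\tau$ is well defined on $\Lambda$. Put $u=e^{\tau/r}$ and $T=r\prod d_i^{d_i/r}$.

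Suppose $n\ge3$. Givental's mirror theorem \cite{Gi}, combined with \cite[\S2]{Ir}, gives $\cZ^\tau_w=(2\pi)^{n/2}Z^X_{\tau-r\log w}$ for $r\ge2$. The eigenvalues of $c_1(X)\star_\tau$ are the $Tue^{2\pi ik/r}$, together with $0$ if $X\ne\PP^n$. For $r=1$, put $D=\prod d_i!$. Then the charge has an extra factor $\exp(De^\tau/w)$ and all eigenvalues are shifted by $-De^\tau$. Scalar factors are absorbed by the $\C$-action, so we work with $Z^X$.

The charge $Z^X$ identifies $\Lambda_\C$ with the solution space of
\begin{equation}\label{E:qde}
(-\partial_\tau)^{n+1}f=e^\tau\prod_i\Bigl(d_i\prod_{0<j<d_i}(-d_i\partial_\tau-j)\Bigr)f .
\end{equation}
For real $\tau$, $f_X$ is the integral of $G_X(s)e^{-\tau s}/2\pi i$ over a vertical line. Barnes' asymptotic formula \cite[\S5.7]{Lu} gives
\begin{equation}\label{E:barnes}
f_X\sim c\,u^{-n/2}e^{-Tu}\qquad(|\arg u|\le\pi).
\end{equation}

Suppose $Z^X$ lifts on $\C$. Apply Lemma \ref{L:schwarz} on discs of radius $(1+|\Re\tau|)/2$ when $\Re\tau\le0$, and of radius one otherwise. We get
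\begin{equation}\label{E:ell}
\|\partial_\tau Z^X\|\le\ell(\Re\tau),\qquad \ell(x):=\begin{cases}C/(1+|x|)&x\le0,\\ Ce^{x/r}&x\ge0.\end{cases}
\end{equation}
Note that $\ell$ is increasing and $\ell(x+s)\le Ce^{s/r}\ell(x)$ for $s\ge0$. By (S1),
\begin{equation}\label{E:move}
\|Z^X_{\tau'}-Z^X_\tau\|_{\sigma_\tau}\le\exp\Bigl(\int_\tau^{\tau'}\ell\,|d\tau|\Bigr)-1 .
\end{equation}

\subsection{Asymptotics of masses}
\begin{setup}\label{Set}
Let $M$ be smooth and projective. Let $\sigma_u$ be a holomorphic family of stability conditions on $\cD=\Db(M)$, for $u=Re^{i\theta}$ in the universal cover of $\{|u|>R_0\}$. Assume that $Z$ identifies $\Lambda_\C$ with the solutions of a monic equation in $\partial_u$ whose coefficients are holomorphic at $\infty$.

Write the roots of the characteristic polynomial at $\infty$ as $-\lambda$, with multiplicities $n_\lambda$, and put $h_\lambda(\theta)=\Re(-\lambda e^{i\theta})$. Call $\theta$ \emph{generic} if the $h_\lambda(\theta)$ are distinct, and \emph{admissible} if $\theta+\pi/2$ is generic. Assume that along each generic ray, the filtration of $\Lambda_\C$ by exponential growth rate is defined over $\Q$.
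\end{setup}

\begin{lem}\label{L:rational}
Every lift of $Z^X$ on $\C$ satisfies Setup \ref{Set}. The $\lambda$ are the $Te^{2\pi ik/r}$, each simple, and $0$ with multiplicity $n+1-r$.
\end{lem}
\begin{proof}
Only rationality needs proof. Let $Q(x)=\prod(x^{d_i}-1)/(x-1)$, which has degree $n+1-r$. Let $P\in\Q[x]$ have smaller degree. The rational class $P(\cO(1))/Q(\cO(1))$ has charge
\[
\frac1{2\pi i}\int_{\Re s=\eps}G_X(s)\frac{P(e^{2\pi is})}{Q(e^{2\pi is})}e^{-\tau s}\,ds\qquad\Bigl(-\frac{r\pi}2-2\pi<\Im\tau<\frac{r\pi}2\Bigr).
\]
Moving the contour to the right gives an expansion in powers of $u$ and $\log u$, which is nonzero if $P\ne0$. By \eqref{E:barnes}, suitable line bundles realize the $r$ exponentials. Together these classes give a rational basis adapted to the filtration. Twisting by $\cO(1)$ covers the remaining directions.
\end{proof}

We now work in Setup \ref{Set}. On a narrow sector about any direction, the equation can be block diagonalized \cite[\S12]{Wa}. Thus $Z=\sum Z_\lambda$, and the vectors $Y_\lambda=((\partial_u+\lambda)^kZ_\lambda)_{k<n_\lambda}$ satisfy
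\[
Y_\lambda'=(-\lambda+N_\lambda+o(1))Y_\lambda ,
\]
where $N_\lambda$ is the nilpotent shift. For semistable $E$, put $y_\lambda=Y_\lambda(E)/Z(E)$, so that $\sum_\lambda y_{\lambda,0}=1$. By Lemma \ref{L:schwarz}, $\|Z'\|$ and $y=(y_\lambda)$ are bounded. Let $e_0$ be the first basis vector, and let $C_\eta$ be the circular cone $\{y:|y-(\Re y_0)e_0|\le\eta\Re y_0\}$.

\begin{lem}\label{L:cone}
There is $c_0>0$ with the following property. For each $\eta\in(0,1)$ and all large $R$, on a slightly smaller sector, every semistable object satisfies $\dist(y_\lambda,C_\eta)\le e^{-c_0R}$ for all $\lambda$.
\end{lem}
\begin{proof}
With $\xi=-Z'(E)/Z(E)$ we have $y_\lambda'=(\xi-\lambda+N_\lambda+o(1))y_\lambda$. The limiting vector field vanishes only at the \emph{vertices}, the points where one $y_\lambda$ equals $e_0$ and the others are $0$. So $\Delta|y|^2=4|y'|^2$ is bounded below at any fixed distance from the vertices.

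Let $\Sigma$ be the convex hull of the vertices. Apply Lemma \ref{L:comp} on a disc of large radius $L$ about $u_0$, with
\[
\psi=\dist(y,\Sigma)^2+\eps|y|^2,\qquad \beta=C\eps+C|u-u_0|^2/L^2 .
\]
This shows $\dist(y,\Sigma)\to0$ as $R\to\infty$.

Now put $\psi_0=\sum_\lambda d_\lambda^2$ with $d_\lambda=\dist(y_\lambda,C_\eta)$. For a circular cone, the Hessian of the squared distance $d^2$ is at least $cd/|y|$ on a real hyperplane. So its Levi form is at least $cd/|y|$, with $c$ independent of $\eta$.

Fix small neighbourhoods of the vertices. Near the vertex $\mu$ we have $d_\mu=0$ for large $R$, by the previous step. For $\lambda\ne\mu$ we have $|y_\lambda'|\ge c|y_\lambda|\ge cd_\lambda$. Hence $\Delta\psi_0\ge c\psi_0$ near the vertices, while $\Delta|y|^2\ge c$ elsewhere.

Suppose $\psi_0\le A$ on the disc of radius $L$ about $u_0$. Let $B$ bound $|y|^2$, and take
\[
\psi=\psi_0+A|y|^2/4B,\qquad \beta=A/2+A|u-u_0|^2/L^2 .
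\]
Where $\psi>\beta$ we have $\psi_0\ge A/4$, so $\Delta\psi\ge cA$. For a fixed $L$, independent of $\eta$, Lemma \ref{L:comp} gives $\psi_0\le A/2$ at $u_0$. Iterating this across the sector proves the lemma.
\end{proof}

For an object $F$ with stable factors $F_a$ of phases $\phi_a$, define the partial masses
\[
M_\lambda(s)=\sum_ae^{s\pi\phi_a}\Re\bigl((1-is)e^{-i\pi\phi_a}Z_\lambda(F_a)\bigr).
\]
They are continuous in $u$, and their sum is $m_s(F)$. Differentiate between walls. The term containing $d\phi_a$ is a bounded multiple of $e^{s\pi\phi_a}|Z(F_a)|\Im y_{\lambda,0}(F_a)$. So for bounded $s$, small $\eta$ and large $R$, Lemma \ref{L:cone} gives $M_\lambda\ge-Ce^{-c_0R}m_s(F)$ and
\begin{equation}\label{E:evol}
\bigl|dM_\lambda-\Re(-(1-is)\lambda\,du)\,M_\lambda\bigr|\le C\bigl(\eta|M_\lambda|+e^{-c_0R}m_s(F)\bigr)|du| .
\end{equation}

\begin{prop}\label{P:h}
For $F\ne0$, the limit $h_F(\theta)=\lim R^{-1}\log m(F)$ exists locally uniformly in $\theta$. On each interval of generic directions it equals one of the $h_\lambda$. Moreover:
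\begin{enumerate}
\item $R^{-1}\log m_s(F)$ tends to $H_F(\theta,s):=\sqrt{1+s^2}\,h_F(\theta-\arctan s)$, which is convex in $s$;
\item $\pi\phi^\pm(F)/R\to\pm h_F(\theta\mp\pi/2)$;
\item if $h_F=h_\lambda$ near $\theta_0$, then $h_F\ge h_\lambda$ on $[\theta_0-\pi,\theta_0+\pi]$.
\end{enumerate}
\end{prop}
\begin{proof}
Perron's theorem \cite[Ch.~IV]{Co} says that if $M\neq0$ satisfies $M'=AM+o(|M|)$ for a constant matrix $A$, then $R^{-1}\log|M|$ tends to the real part of an eigenvalue of $A$. So by \eqref{E:evol}, $R^{-1}\log m_s(F)$ tends to $\Re(-(1-is)\lambda e^{i\theta})$ for some $\lambda$.

These functions are locally equi-Lipschitz in $(\theta,s)$, so the limit is continuous. Hence $\lambda$ is locally constant while $\theta-\arctan s$ is generic. This gives the formula in (1). Convexity is H\"older's inequality. All masses are at least $e^{-CR}$ by (S1), so letting $s\to\pm\infty$ gives (2). Part (3) follows from convexity.
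\end{proof}

\subsection{Semiorthogonal decompositions}
Fix any direction $\theta_0$ and a value $a$ among the $h_\lambda(\theta_0)$. Put $J=\{\lambda:h_\lambda(\theta_0)=a\}$. The common kernel in $\Lambda_\C$ of the $Z_\lambda$ with $h_\lambda(\theta_0)>a$ is rational. Inside it, the kernel of each $Z_\lambda$ with $\lambda\in J$ is also rational, since it is the sum of two filtration steps, one from each side of $\theta_0$. So these maps have discrete image on integral classes.

Take $\delta>0$ small. Call an object \emph{small} if its mass is at most $e^{(a+2\delta)R}$. On a sufficiently narrow sector and for large $R$, discreteness and Lemma \ref{L:cone} give the following.
\begin{itemize}
\item[$(*)$] Let $E$ be a stable factor of a small object. Then $Z_\lambda(E)=0$ if $h_\lambda(\theta_0)>a$. For $\lambda\in J$, either $Z_\lambda(E)=0$, or $|Y_\lambda(E)|\ge e^{(a-\delta)R}$ and $y_\lambda\in C_{2\eta}$. In the second case $E$ contributes at least $e^{(a-2\delta)R+s\pi\phi(E)}$ to $M_\lambda(s)$.
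\end{itemize}

\begin{lem}\label{L:separate}
Suppose $h_F(\theta_0)=a$. Then $F$ is an iterated extension of objects $E$, each of which satisfies $h_E(\theta_0)<a$ or has $h_E=h_\lambda$ near $\theta_0$ for a single $\lambda\in J$.
\end{lem}
\begin{proof}
Choose $\eta\ll\delta\ll s_0\ll c_0$. The numbers $p_\lambda=\Im(-\lambda e^{i\theta_0})$ are distinct for $\lambda\in J$. On the ray $\theta_0$ and for $s=\pm s_0$, \eqref{E:evol} gives $M_\lambda(s)\le e^{(a+sp_\lambda+\delta)R}$ for large $R$. By $(*)$, a stable factor of $F$ with $Z_\lambda\neq0$ has $|\pi\phi-p_\lambda R|\le3\delta R/s_0$. So at a distant point $u_0$ of the ray, each stable factor $E$ of $F$ has $Z_\lambda(E)\ne0$ for at most one $\lambda\in J$. Also $m(E)\le e^{(a+\delta)|u_0|}$.

Let $I$ consist of all other $\mu$ with $h_\mu(\theta_0)\ge a$. Move outward from $u_0$ along the ray, and then along short arcs. As long as all stable factors of $E$ have $Z_\mu=0$ for $\mu\in I$, \eqref{E:evol} keeps $E$ small with room to spare. While $E$ is small, $(*)$ shows that the continuous function $M_\mu(0)$ cannot leave the value $0$. So the $M_\mu$ with $\mu\in I$ vanish far out on a narrow sector.

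Apply Perron's theorem to the remaining components. On nearby generic rays, $h_E$ is not one of the $h_\mu$ with $\mu\in I$. The lemma follows by continuity of $h_E$.
\end{proof}

\begin{thm}\label{T:stokes}
In Setup \ref{Set}, let $\theta$ be admissible. Let $\cD_\lambda$ consist of $0$ and the objects with $h_F=h_\lambda$ on $[\theta-\pi/2,\theta+\pi/2]$. Then $\cD=\langle\cD_\lambda\rangle$, ordered by $\Im(-\lambda e^{i\theta})$. The lattice $v(\cD_\lambda)$ has rank $n_\lambda$. For large $R$, $\sigma_u$ is split with respect to this decomposition.
\end{thm}
\begin{proof}
Let $c$ differ from all the slopes $p_\lambda=\Im(-\lambda e^{i\theta})$. Let $\cD^{>c}$ and $\cD^{<c}$ be the triangulated subcategories defined by $\lim\pi\phi^-/R>c$ and $\lim\pi\phi^+/R<c$. Clearly $\Hom(\cD^{>c},\cD^{<c})=0$.

The function $H_F(\theta,\cdot)$ is convex, with linear pieces of the form $h_\lambda(\theta)+sp_\lambda$. So
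\[
x(F)=\inf_s\,(H_F(\theta,s)-cs)
\]
takes only finitely many values. If $x(F)=-\infty$, then $F$ lies in $\cD^{>c}$ or $\cD^{<c}$. Otherwise the infimum is attained at a corner $s_0$. Lemma \ref{L:separate} for $\theta_0=\theta-\arctan s_0$ writes $F$ as an extension of objects with smaller $x$. By induction, $\cD=\langle\cD^{<c},\cD^{>c}\rangle$. Varying $c$ gives the decomposition.

A nonzero solution in $v(\cD_\lambda)_\C$ grows at most at the rate $h_\lambda$ on a closed half-plane whose boundary directions are generic. By the Phragm\'en--Lindel\"of theorem it has exactly this rate there. So the $v(\cD_\lambda)_\C$ split the growth filtration, which gives the ranks. The last assertion is Lemma \ref{L:split}(2).
\end{proof}

\subsection{The lightest factor}
Suppose in addition that the $\lambda$ are the simple roots $Te^{2\pi ik/r}$, and possibly $0$. Suppose that $u\mapsto e^{-2\pi i/r}u$ corresponds to tensoring with a line bundle $\cL$. Suppose finally that some $v_0\in\Lambda$ has
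\[
z(u):=Z_u(v_0)\sim c\,u^{-n/2}e^{-Tu}\quad\text{for }u>0,\qquad n=\dim M .
\]
This solution is recessive on the ray $\theta=0$, so the asymptotic formula holds for $|\theta|\le\pi$.

Let $\cN$ consist of $0$ and the objects with $h_F(0)=-T$. Put $\cN(k)=\cN\otimes\cL^k$ and $\theta_k=2\pi k/r$. By Proposition \ref{P:h}(3), nonzero objects of $\cN$ have $h_F=h_T$ on $[-\pi,\pi]$. So $\cN=\cD_T$ for every admissible $\theta$ with $|\theta|<\pi/2$, and $v(\cN)\subset\Q v_0$. The stability condition on $\cN$ is therefore given by a heart of finite length, on which the charge is a positive multiple of $z(u)$.

\begin{prop}\label{P:light}
\begin{enumerate}
\item Let $\theta$ be generic and admissible, and let $c\geq0$. Then $\cD^{>c}$ is generated by the $\cN(k)$ with $0<\theta_k-\theta<\pi$ and $T\sin(\theta_k-\theta)>c$. The symmetric statement holds for $\cD^{<-c}$.
\item $\Hom(\cN(k),\cN)=0$ for $0<k<r$.
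\item Suppose the Serre functor $\mathsf S$ sends each simple $F\in\cN$ to $F\otimes\cL^{-r}[n]$. Then the simple objects of $\cN$ are exceptional and mutually orthogonal.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We have $\cD^{>c}=\{F:h_F(\theta+\pi/2)<-c\}$. Masses add over the factors of the decomposition in direction $\theta+\pi/2$. The factors of negative growth in that direction are the stated $\cN(k)$.

(2) In the direction $\theta=\theta_k/2$, the phases of $\cN(k)$ tend to $+\infty$ and those of $\cN$ tend to $-\infty$.

(3) Let $F\in\cN$, $|\theta|\le\pi$ and $R\gg0$. By $(*)$, each stable factor $E$ of $F$ has $Z_T(E)=\nu(E)z(u)(1+o(1))$ for a rational number $\nu(E)$ of bounded denominator. If $\nu(E)\ne0$, its phase is $k+\arg z(u)/\pi+o(1)$ for some integer $k$, and $(-1)^k\nu(E)>0$.

Let $\nu_k$ be the sum of the $|\nu(E)|$ over the factors at level $k$. Up to sign, this is the value of $\nu$ on a truncation of $F$, and any factor crossing the ends of the truncation has $\nu=0$. So $\nu_k$ is locally constant in $u$. In particular $P_F(s)=\sum\nu_ke^{\pi sk}$ is constant in $s$ exactly when $F$ is in the heart.

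On the rays $\theta=\pm\pi$ the root $T$ dominates. For small $s$, \eqref{E:evol} makes the other partial masses exponentially smaller. Hence
\[
m_s(F)\sim P_F(s)\,|z(u)|\,e^{s\arg z(u)}\qquad(\theta=\pm\pi).
\]
Let $F$ be simple. Passing from $\theta=-\pi$ to $\theta=\pi$ changes $\arg z$ by $-\pi n+o(1)$, which cancels the shift $[n]$. So $m_s(\mathsf SF)\sim m_s(F)$ on the ray $\theta=-\pi$.

Let $\mathsf S_\cN$ be the Serre functor of $\cN$. The cone of $\mathsf S_\cN F\to\mathsf SF$ lies in $\cN^\perp$. For admissible $\theta$ just above $-\pi/2$, $\cN$ is the last factor of the decomposition, so this cone has $h(-\pi)<T$. By (S4), $P_{\mathsf S_\cN F}=P_F$. Thus $\mathsf S_\cN F$ lies in the heart, and Serre duality gives $\Hom(F,F'[k])=0$ for all simple $F'$ and all $k>0$.
\end{proof}

\section{Verification of the conjectures for complete intersections}\label{S:verification}

The following statement is proved by induction in \S\S\ref{SS:Pn}--\ref{SS:hyp}.

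\begin{thm}\label{T:main}
Let $X$ be as in \S\ref{SS:QC}.
\begin{enumerate}
\item $Z^X$ has an $\cO(1)$-equivariant lift on $\C$.
\item For each $\tau$ and each object $G$ there is $C$ with $\sum_k\dim\Hom(G,E[k])\le C\,m_\tau(E)$ for all $E$.
\item $\cN=\langle\cO_X\rangle$.
\end{enumerate}
\end{thm}

\subsection{Projective spaces}\label{SS:Pn}
For $X=\PP^n$, part (1) implies the others. Indeed, let $F\in\cN$ be simple. Proposition \ref{P:light} gives $F^\vee\otimes F\cong\cO$. So $F$ is a shifted line bundle, and its class forces it to be a shift of $\cO$. Then $\sigma_u$ is split with respect to a full exceptional collection for large $u$ on an admissible ray, which gives (2) there. By (S1), it holds everywhere.

We prove (1) by induction on $n$. Let $Y=\PP^{n-1}$ and $g=Z^Y$; for $n=1$ take $Y$ a point and $g$ constant. Let $\rho:M\to Y$ be the bundle of Proposition \ref{P:P1} with $L=\cO(1)$. For $n\ge2$ it is the blow-up $\beta:M\to\PP^n$ at a point, with exceptional divisor $S$, and $\cO(S)=\cO(H)\otimes\rho^*\cO(-1)$.

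\textbf{Step 1: the charge.} Define
\[
W_{\tau_1,\tau_2}=\int\exp(-e^\xi-e^{\tau_1-\xi})\,g_{\tau_2+\xi}\,d\xi,\qquad Z_{\tau_1,\tau_2}\,\iota_k=W_{\tau_1-2\pi ik,\tau_2},
\]
where the contour runs from $-\infty+i\Im\tau_1$ to $+\infty$. This respects \eqref{E:euler}: the difference of the contours for $k$ and $k-1$ is unchanged by the substitution corresponding to $\cO(-S)$. The charge is equivariant for $\cO(H)$ in $\tau_1$ and for $\rho^*\cO(1)$ in $\tau_2$.

Put $p=e^{\tau_1}$, $a=e^{\tau_2}$ and $q=ap$. Put $\mathsf x=-\partial_1$, $\mathsf s=-\partial_2$ and $\mathsf d=\mathsf x-\mathsf s$. For $n\ge2$, integration by parts gives $\mathsf{xd}Z=pZ$ and $\mathsf s^nZ=a\mathsf dZ$. Write $(\mathsf d)_k=\mathsf d(\mathsf d+1)\cdots(\mathsf d+k-1)$. From $\mathsf{ds}Z=(p-\mathsf d^2)Z$ we get
\begin{equation}\label{E:rec}
(\mathsf d)_{k+1}\mathsf s^{k+1}Z=(p-\mathsf d(\mathsf d+k))(\mathsf d)_k\mathsf s^kZ ,
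\end{equation}
and there is a similar recursion for $\mathsf x$. They yield two monic equations of order $2n$:
\begin{align}
(p-\mathsf d(\mathsf d+n-1))\cdots(p-\mathsf d^2)Z&=(\mathsf d)_n\,a\,\mathsf dZ,\label{E:d}\\
(\mathsf x(\mathsf x+n-1)-p)\cdots(\mathsf x^2-p)Z&=(\mathsf x+1)_{n-1}\,qZ.\label{E:x}
\end{align}

Put $y=2e^{\tau_1/2}$, $\tau_Y=\tau_2+\tau_1/2$ and $\ell=\ell(\Re\tau_Y)$. Then $W=\int e^{-y\cosh b}g_{\tau_Y+b}\,db$. Let $|\Im\tau_1|\le2\pi$, with $\Re\tau_1$ bounded below. We can choose the contour through $b=0$ so that $\Re(y(\cosh b-1))\ge c|y|(\cosh s-1)$, where $s$ is arclength. The Bessel function $z(\tau_1)=2K_0(y)$ has no zeros in this range \cite[\S15.7]{Wat}. So \eqref{E:move} gives, in the norm of $\sigma^Y_{\tau_Y}$,
\begin{equation}\label{E:bessel}
\|W/z-g_{\tau_Y}\|\le C\ell|y|^{-1/2}\qquad\text{whenever }\ell\le|y|^{1/2}.
\end{equation}
Let $|y|\to\infty$ with $\Re\tau_2$ bounded above. For $n\ge3$ the right side tends to $0$.

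For $n=2$ we only have $\ell=O(|y|^{1/2})$, but then $g''=e^{\tau}g$. Put $\omega^2=e^{\tau_Y}=ay/2$. On the scale $b=O(|y|^{-1/2})$,
\[
g_{\tau_Y+b}=\cosh(\omega b)\,g_{\tau_Y}+\omega^{-1}\sinh(\omega b)\,g'_{\tau_Y}+o(1).
\]
The Gaussian integral then gives $\|e^{-a/4}W/z-g_{\tau_Y}\|\to0$. The factor $e^{a/4}$ does not depend on $k$.

\textbf{Step 2: large volume.} On the strip $0\le\Im\tau_1\le2\pi$, put $\zeta=\log(z(\tau_1-2\pi i)/z(\tau_1))$. On both edges, $\Im\zeta=\arctan(\pi I_0/K_0)\in(0,\pi/2)$, evaluated at $|y|$. At the left end $\zeta\to0$, and at the right end $\zeta=2y+\pi i/2+o(1)$. By the minimum principle, $\Im\zeta$ has a positive lower bound when $\Re\tau_1$ is bounded below.

Now use \eqref{E:bessel} and \eqref{E:P1mass}. When $\Re\tau_Y\le-C_0$, with $C_0$ depending on the lower bound for $\Re\tau_1$, the charge $Z$ is a small perturbation of the charge in Proposition \ref{P:P1}. So it lifts.

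The lifts on the two edges match under $\cO(H)$, and it suffices to check this at one point. There $\iota_0$ and $\iota_1$ shift phases by nearly the same amounts for both lifts. By the amplitudes of $p_0$ and $p_1$, the phases of the two lifts differ by less than $1-c$, and (S2) applies. For $n=1$ there is no condition on $\tau_Y$ and $z=f_{\PP^1}$, so this proves the theorem for $\PP^1$.

Let $n\ge2$, fix $x_0\ll0$, and construct the lift for $\Re\tau_1\ge2x_0$. As $\Re\tau_2\to-\infty$, the charge and its $\tau_1$-derivatives approach those of the Bessel model, which satisfies $\partial_1^2=p$. Lemma \ref{L:schwarz} gives, on the line $\Re\tau_1=x_0$,
\[
\|\partial_1Z\|\le C/|x_0|,\qquad \|\partial_1^kZ\|\le Ce^{x_0}\quad(2\le k<2n).
\]
By \eqref{E:x}, the function $\partial_1^{n+1}Z$ satisfies an equation with exponents $1,\dots,n-1$, forced by $O(p)$ times the derivatives of $Z$. These derivatives grow at most polynomially to the left. So $\partial_1^{n+1}Z$ is at most $Ce^{x_0}e^{-s/2}$ times the initial mass at distance $s$ to the left. Lemma \ref{L:LV} applies with $\eps=C/|x_0|$. We obtain an equivariant lift on
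\[
\Omega=\{\Re\tau_2+\tfrac12\max(\Re\tau_1,x_0)\le-C_0\}.
\]

\textbf{Step 3: Hartogs extension.} Fix $x_1>0$, and let $P$ be large. Put $\delta=P^{-1/8}$ and $K=x_1+C_0+\log P$, and choose an integer $k>\log P$. Consider the periodic curves
\[
\tau_2=c+\tau_1/k-K\varpi_\delta(p/P),\qquad -L\le\Re\tau_1\le\log P,\qquad\Re c\le x_1 .
\]
They lie in $\Omega$ for $\Re c\ll0$. Their left edges lie in $\Omega$ if $L$ is large. The parts of the right edges with $|1-p/P|\le\delta$ lie in $\Omega$ by the choice of $K$.

On the rest of the right edges, $\Re\tau_2\le x_1+1$. By Step 1, the charge lifts on $\cA_0$ and $\cA_1$ there. The gap is at least $\Im\zeta/\pi-C(1+\ell)\ge cP^{3/8}-CP^{1/4}$, which is large. So we have a split lift, and it agrees with the one on $\Omega$ for $\Re c\ll0$.

Corollary \ref{C:hartogs} lifts all the curves. Since $K\delta\to0$ as $P\to\infty$, they exhaust $\C^2$. By uniqueness of path lifting we obtain an equivariant lift on $\C^2$.

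\textbf{Step 4: the exceptional divisor.} Fix $\tau=\tau_1+\tau_2$. Put $r=n-1$, $u=e^{(\tau_2-\pi i)/r}$ and $\cL=\cO(-S)$. Equation \eqref{E:d} has the form required in Setup \ref{Set}. Its roots are $0$, with multiplicity $n+1$, and the $re^{2\pi ik/r}$.

The contour for $\cO_S$ is a Hankel contour in $e^\xi$. Expanding in $p$ gives, for $u>0$,
\[
Z(\cO_S)=\int\Gamma(s)^n\sum_{m\ge0}\frac{p^m}{m!\,\Gamma(1+m+s)}\,u^{-rs}\,ds\sim c\,u^{-n/2}e^{-ru}
\]
by the saddle point method on a vertical line. Next let $\Re\tau_2\to\infty$ with $|\Im\tau_2|<\pi$. By \eqref{E:barnes} and dominated convergence,
\begin{equation}\label{E:toPn}
Z(\cO(kH))\longrightarrow\int\exp(-e^{\tau-\xi})f_Y(\xi)\,d\xi\Big|_{\tau\mapsto\tau-2\pi ik}=f_{\PP^n}(\tau-2\pi ik),
\end{equation}
locally uniformly in $\tau$.

The map from $K_0(M)_\C$ to solutions of \eqref{E:d} is injective. To see this, suppose $Z(v)$ vanishes for all $u$. By \eqref{E:rec}, each $\mathsf s^kZ(v)$ is a polynomial in $p$. Once one of them is nonzero, so are all later ones, because $\mathsf{ds}=p-\mathsf d^2$ raises the degree. Since $\mathsf s^nZ=a\mathsf dZ$, they all vanish, and $Z(v)=0$ for all $\tau$. Now write $v$ in terms of the $\cO(kH)$ and $r$ consecutive twists of $\cO_S$. Along a generic ray, the growing exponentials, then \eqref{E:toPn}, then the decaying exponentials show that $v=0$.

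The same basis shows that the growth filtrations are rational. So Setup \ref{Set} holds.

By \eqref{E:x} and Lemma \ref{L:schwarz}, $\|\partial_1Z\|$ is bounded while $p$ and $q$ are. Hence $h_F$ does not depend on $\tau$, and splitting holds locally uniformly in $\tau$. It follows that $\cO(H)$ preserves the heart of $\cN$. As $K_0(\cN)=\Z$, this heart has a single simple object $F$, and $F(H)\cong F$. Since $\omega_M=\cL^{-r}(-(n+1)H)$, Proposition \ref{P:light}(3) shows that $F$ is exceptional.

The connected automorphism group of $M$ fixes every stability condition \cite[Thm.~3.5.1]{Po}, and so it fixes $F$. Its orbits are $S$ and $M\setminus S$. Since $F(H)\cong F$, the cohomology sheaves of $F$ are homogeneous and supported on $S$.

Put $G=\rho_*(F^\vee\otimes F)$. Then $\mathrm H^\bullet(G)=\C$, $\mathrm H^\bullet(G(-k))=0$ for $0<k<r$, and $\mathrm H^\bullet(G(-r))=\C[-n]$. So $G$ is an extension of $\cO(-1)[-1]$ by $\cO$. At the generic point of $S$, the complex $F^\vee\otimes F$ therefore has total length two, so $F$ is a shift of the residue field there. By homogeneity $F$ is a shifted line bundle on $S$. Its class shows that $\cN=\langle\cO_S\rangle$.

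\textbf{Step 5: the limit.} Take $\theta<0$ small. By Proposition \ref{P:light}(1), the decomposition of Theorem \ref{T:stokes} coarsens to
\[
\langle\cO_S(-j),\dots,\cO_S(-1),\ \cD_0,\ \cO_S,\dots,\cO_S(r-j-1)\rangle
\]
for some $j$. Orlov's blow-up formula gives $\cD_0=\beta^*\Db(\PP^n)$. Restrict $\sigma$ to this factor. By \eqref{E:toPn} and Corollary \ref{C:limit}, the restrictions converge to an equivariant lift of $Z^{\PP^n}$.\qed

\subsection{Hypersurface sections}\label{SS:hyp}
By Bertini's theorem, a smooth complete intersection $X$ is a hypersurface in a smooth complete intersection $Y$ of smaller codimension: take general equations, largest degrees first. Let $X$ have degree $d$ in $Y$, and let $Y$ have index $r_Y$. Then $\alpha:=d/r_Y<1$. We assume Theorem \ref{T:main} for $Y$ and prove it for $X$. Put $g=Z^Y$, and let $\ell$ be the function \eqref{E:ell} for $Y$.

\textbf{Step 1: the charge.} On the root stack $\cY$, with lattice $\Lambda_Y\oplus\Lambda_X$, define
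\[
Z_{\tau,t}=\frac1{\sqrt{2\pi}}\int_0^\infty\Bigl(e^{(t+iy)^2/2}g_{\tau+d\log(-iy)}\,\pi_*+e^{(t-iy)^2/2}g_{\tau+d\log(iy)}\,\pi_!\Bigr)dy .
\]
It is entire and $\cO(1)$-equivariant in $\tau$, and
\begin{equation}\label{E:sym}
Z_{\tau,t}(E\otimes\cM)=Z_{\tau-\pi id,-t}(E).
\end{equation}
The model for it is $z_+(t)=e^{t^2/2}I(t)$, where $I(t)=(2\pi)^{-1/2}\int_0^\infty e^{ity-y^2/2}dy$.

Let $t$ lie in the closed first quadrant. Then $\Re I>0$, and $\Im I>0$ if $\Re t>0$. Also $I\sim i/(t\sqrt{2\pi})$ at infinity, and $0<z_+\le\frac12$ on the imaginary axis. So $\zeta=\log z_+$ stays in some $S_\delta$, and $\Im\zeta\ge\Im t^2/2$.

Put $\langle t\rangle=1+|t|$ and $x_\pm=\Re\tau\pm d\log\langle t\rangle$. On $\cA$, the two integrals join to an integral of $e^{(\eta-t)^2/2}g_{\tau+d\log\eta}$ over a vertical line in $\eta$. We move this line to pass through $1+t$. The integral of $\ell$ from $\eta=1+t$ to $\eta=1+t+iy$ is at most $C\ell(x_+)\langle t\rangle^{-1}|y|\log(2+|y|)$. On $\cK_+$, we rotate the contour to $\arg y=\pi/8$, where $|e^{ity-y^2/2}|\le Ce^{-c\langle t\rangle|y|}$. Now \eqref{E:move} gives
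\begin{equation}\label{E:rootest}
\|Z\pi^*-g_{\tau+d\log(1+t)}\|\le C\ell(x_+)/\langle t\rangle,\qquad \|z_+^{-1}Z\kappa_+-g_{\tau-d\log\langle t\rangle}\,i_*\|\le C\ell(x_-),
\end{equation}
whenever the right sides are small. The norms are those of $\sigma^Y$, and of its restriction to $X$, at the indicated points.

\textbf{Step 2: two regions.} Let $C_0$ be large, and put
\[
\Omega_1=\{\Re\tau\le-C_0\log(2+|t|)\}.
\]
On $\Omega_1$, both points in \eqref{E:rootest} are at distance $O(1/C_0)$ from $\sigma^Y_\tau$. So Proposition \ref{P:root} and a small deformation lift $Z$ over the first quadrant. The fourth quadrant is symmetric, and \eqref{E:sym} gives the other two.

The four lifts agree at $t=0$, and hence along the axes. Indeed, at $t=0$ the conservative functor $\Psi=\pi_*\oplus\pi_!$ has amplitude $[-\eps,\eps]$ for each of them, with $\eps$ small. This determines $\phi^\pm(E)$ up to $\eps$, as follows. Let $E_1\to E\to E_2$ split off the top HN factor. If $\phi^+(\Psi E)<\phi^+(E)-\eps$, then $\Psi E_1[1]$ would be a summand of $\Psi E_2$, which its phases forbid. The argument for $\phi^-$ is dual. Now (S2) applies.

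Let $\Omega_2$ be defined by
\[
x_-\le-C_0,\qquad\ell(x_+)\le\langle t\rangle/C_0,\qquad|\Im t^2|\ge C_0\Bigl(1+\ell(x_+)+\int_{x_-}^{x_+}\ell\Bigr).
\]
There \eqref{E:rootest} gives stability conditions on $\cA$ and $\cK_+$ with gap at least $c|\Im t^2|>1$, and similarly in the other quadrants. So we have a split lift on $\Omega_2$. It agrees with the previous lift on $\Omega_1\cap\Omega_2$. Both regions are preserved when $\Re\tau$ decreases.

\textbf{Step 3: Hartogs extension.} Fix $x_1>0$, and let $P$ be large. Put $\delta=P^{-1/2}$ and $K=x_1+C_0\log(2+P)$. Consider the discs
\[
\tau=c-K\sum_{\omega^4=1}\varpi_\delta(\omega t/P),\qquad|t|\le P,\qquad\Re c\le x_1 .
\]
Their boundaries lie in $\Omega_1$ near the axes. Elsewhere they lie in $\Omega_2$, because $\ell(x_+)\le CP^\alpha$ and $|\Im t^2|\ge cP^{3/2}$. Since $K\delta\to0$, Corollary \ref{C:hartogs} gives a lift on $\C^2$. It extends the lifts on $\Omega_1$ and $\Omega_2$, and it respects \eqref{E:sym} and $\cO(1)$-equivariance.

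\textbf{Step 4: derivative bounds.} Put $\omega=1+e^{x_+/r_Y}$. We claim that where $\omega\le C\langle t\rangle^2$,
\begin{equation}\label{E:lip}
\|\partial_\tau Z\|\le C\omega,\qquad\|\partial_tZ\|\le C\langle t\rangle .
\end{equation}
Let $Z_k$ be defined like $Z$, with an extra factor $\eta^k=(\mp iy)^k$ in the integrals. Write \eqref{E:qde} for $Y$ as $(-\partial)^Mg=e^\tau Q(\partial)g$, where $\deg Q=M-r_Y$. Then
\[
Z_{k+2}=tZ_{k+1}-(d\,\partial_\tau+k+1)Z_k,\qquad(-\partial_\tau)^MZ_k=e^\tau Q(\partial_\tau)Z_{k+d}.
\]
Freeze $t$ and $\omega$, and put $D=\partial_\tau/\omega$. Let $\mathcal R$ be the polynomial ring in the five quantities
\[
e^\tau\langle t\rangle^d/\omega^{r_Y},\qquad t/\langle t\rangle,\qquad \omega/\langle t\rangle^2,\qquad 1/\langle t\rangle,\qquad 1/\omega .
\]
These are bounded on a unit disc in $\tau$, and $D$ acts on $\mathcal R$ as a derivation. Since $(d+1)/2<r_Y$, the relations above define an action of $D$ on the free $\mathcal R$-module with basis $D^jZ_0$ and $D^jZ_1/\langle t\rangle$, for $j<M$. This module is noetherian, so $Z_0$ satisfies a monic equation in $D$ with coefficients in $\mathcal R$. Lemma \ref{L:schwarz} gives the first bound. The second follows from the same lemma in the variable $t$, because $\partial_t^2Z=t\partial_tZ-d\,\partial_\tau Z$.

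\textbf{Step 5: the limit.} Fix $\beta\in(\alpha,1)$. Let $t\to\infty$ in the first quadrant, with $\Im t^2\ge|t|^{2\beta}$. Let $\tau'$ range over a compact set, and put $\tau=\tau'+d\log t-\pi id$.

The point with the same $t$ and $\Im\tau$ but with $\Re\tau=0$ lies in $\Omega_2$, with gap at least $c|t|^{2\beta}$. By \eqref{E:lip}, the horizontal path from there to $\tau$ has length $O(|t|^{2\alpha})$. So $\sigma_{\tau,t}$ is still split along $\langle\cA,\cK_+\rangle$.

Substitute $y=ix/t$ in the definition of $Z$, and use $\Gamma(1-ds)\sin(\pi ds)=\pi/\Gamma(ds)$ termwise in \eqref{E:charge}. This gives
\[
-\frac{te^{-t^2/2}}{\sqrt{2\pi}}\,Z_{\tau,t}\,\kappa_+\longrightarrow\frac1{2\pi i}\int_0^\infty e^{-x}g_{\tau'-\pi id+d\log x}\,i_*\,dx=Z^X_{\tau'} .
\]
Corollary \ref{C:limit} now gives Theorem \ref{T:main}(1), and it shows that
\begin{equation}\label{E:massX}
m_{\tau,t}(\kappa_+F)\sim\sqrt{2\pi}\,|e^{t^2/2}/t|\;m^X_{\tau'}(F).
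\end{equation}
The new family is connected by a path to a restriction of $\sigma^Y$. So (2) for $G=\cO_X(k)$ follows from (2) for $Y$ by adjunction. These line bundles split generate, which proves (2).

\textbf{Step 6: the structure sheaf.} We claim that for $x,w_0>0$,
\begin{equation}\label{E:laplace}
m^X_{-d\log x}(\cO_X)\le\frac x{2\pi}\int_{\mathbf R}e^{xw_0}\,m^Y_{d\log(w_0+iy)}(\cO_Y)\,dy .
\end{equation}
For $s>0$ and real $y$, put $w=w_0-sx+iy$, $\tau=\frac d2\log s$ and $t=w/\sqrt s$. From the integral formula, $U=e^{xw+sx^2/2}Z_{\tau,t}$ satisfies the heat equation $\partial_sU=\frac12\partial_y^2U$. Put
\[
\mu(s,y)=|e^{xw+sx^2/2}|\;m_{\tau,t}(\cO_\cY).
\]
At any point let $E_a$ be the HN factors of $\cO_\cY$, and let $\vartheta_a=\arg U(E_a)$ there. By (S3), the solution $\sum\Re(e^{-i\vartheta_a}U(E_a))$ touches $\mu$ from below at that point. So $\mu$ is a subsolution. By \eqref{E:lip}, $\mu\le Ce^{Cy^2}$ on compact intervals of $s$. The parabolic maximum principle therefore bounds $\mu(s,\cdot)$ by the heat flow of $\mu(\eps,\cdot)$, for $0<\eps<s$.

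Let $\eps\to0$. For $|y|\ge C\eps\log\log(1/\eps)$ the point lies in $\Omega_2$. There \eqref{E:rootest} gives
\[
\mu(\eps,y)\le(1+o(1))\,\mu_0(y),\qquad \mu_0(y):=e^{xw_0}m^Y_{d\log(w_0+iy)}(\cO_Y).
\]
On the remaining interval, \eqref{E:lip} bounds $\mu$ by a power of $\log(1/\eps)$, so this interval contributes nothing in the limit. Hence
\[
\mu(s,y)\le(2\pi s)^{-1/2}\int e^{-(y-y')^2/2s}\mu_0(y')\,dy' .
\]

Take $y=-s^\gamma$ with $\alpha<\beta<\gamma<1/(2-\alpha)$, and let $s\to\infty$. Then $-t$ is in the range of Step 5, and $\tau'\to-d\log x$. The $\cK_+$-component of $\cM^{-1}$ is $\kappa_+\cO_X[-1]$. So \eqref{E:sym} and \eqref{E:massX} give
\[
\mu(s,y)\ge(1+o(1))\,\frac{\sqrt{2\pi}}{x\sqrt s}\,e^{-y^2/2s}\,m^X_{-d\log x}(\cO_X).
\]
By (3) for $Y$, we have $\mu_0(y')\le Ce^{-c|y'|^\alpha}$. Also $yy'/s-y'^2/2s\le o(1)|y'|^\alpha$, by the choice of $\gamma$. Dominated convergence gives \eqref{E:laplace}.

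Now let $w_0\to\infty$, and take $x=\alpha T_Yw_0^{\alpha-1}$. We have $\Re(w_0+iy)^\alpha\ge w_0^\alpha$. So (3) for $Y$ bounds the right side of \eqref{E:laplace} by
\[
\exp\bigl(-(1-\alpha)T_Yw_0^\alpha(1+o(1))\bigr)=\exp\bigl(-T_Xu(1+o(1))\bigr),\qquad u=x^{-d/r}.
\]
Thus $\cO_X\in\cN$. By Proposition \ref{P:light}(3), $\cO_X$ is a shift of a simple object of $\cN$, and any other simple object $F$ is orthogonal to it. But $v(F)$ is a nonzero multiple of $v(\cO_X)$, so $\chi(\cO_X,F)\neq0$. Hence there is no other simple object, which proves (3).\qed

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{A}]
Take the lift from Theorem \ref{T:main}. Part (2) bounds $|\chi(G,E)|$ by a multiple of $m(E)$ for every $G$. This is the support property for the numerical Grothendieck group.

For $\Re\tau\ll0$, \eqref{E:ell} shows that $\cO(1)$ changes phases only slightly. So we may restrict successively to smooth hyperplane sections through a point $x$, ending at a finite reduced scheme. Hence $\cO_x$ is semistable.

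Suppose $\cO_x$ had a proper subobject $A$ of the same phase. Nearby, the holomorphic function $Z_\tau(A)/Z_\tau(\cO_x)$ has nonpositive imaginary part, and it is real at the given point. So it is constant, and $v(A)=c\,v(\cO_x)$ with $0<c<1$. This contradicts $\chi(A)\in\Z$. Thus $\cO_x$ is stable.

Let $x$ and $y$ lie on a smooth linear section curve, and choose a semistable object of nonzero rank on that curve. Restriction to points has amplitude $[0,1]$, so $|\phi(\cO_x)-\phi(\cO_y)|\le1$. This difference is an even integer, so it is zero. Any point is joined to a general point by such a curve, so all points have the same phase.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Lemma \ref{L:rational}, Theorem \ref{T:stokes} and Proposition \ref{P:h}, with $u=e^{\tau/r}/w$. The decomposition is locally constant in the admissible direction $\theta$, so we may assume that $\theta$ is also generic.

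We have $\cN(k)=\langle\cO(k)\rangle$. By Proposition \ref{P:light}(1), the subcategories $\cD^{>c}$ and $\cD^{<-c}$ are generated by nested intervals of line bundles. So the decomposition is a mutation of
\[
\langle\cO(k),\dots,\cO(l),\ \cD_0,\ \cO(l+1),\dots,\cO(k+r-1)\rangle
\]
for some $k$ and $l$. Since $\omega_X=\cO(-r)$, this is a mutation of the Kuznetsov decomposition.
\end{proof}

Recall the definition of quasi-convergence \cite{HLJR}, \cite[\S3.1]{KRZ}. An object is \emph{limit semistable} if $\phi^+-\phi^-\to0$ along the path. The path is \emph{quasi-convergent} if two conditions hold. First, every object has a filtration by limit semistable objects whose phases are decreasing and stay separated. Second, for any two limit semistable objects, the difference $\delta$ of their values of $\log m+i\pi\phi$ is such that $\delta/(1+|\delta|)$ converges; here $\phi$ is the mass-weighted average phase.

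\begin{proof}[Proof of Theorem \ref{C}]
The path is eventually split, and all factors other than $\cD_0$ are exceptional. So it is enough to study $\cD_0$. The numbers $a=j/d_i$ are distinct and lie in $(0,1)$. Hence \eqref{E:qde} has a basis of formal solutions $\hat f_i$ without logarithms: the series $e^{-a\tau}(1+O(e^{-\tau}))$, and $r$ exponential solutions.

Let $\Pi_i$ be the differential operators, with coefficients in $\C((u^{-1}))$, which project onto the $\hat f_i$. Truncate them at high order and apply them to $Z$. Since $\|\partial_\tau^kZ\|\le C|u|^k$, we obtain holomorphic functionals $Z_i$ with
\[
\sum Z_i=Z,\qquad\|\partial_\tau Z_i-\mu_iZ_i\|\le C/|u| .
\]
Here $\mu_i$ is a truncation of $\partial_\tau\log\hat f_i$. The $\mu_i$ stay at distance at least $c$ from each other, and $\mu_a=-a+O(1/u)$.

Projections onto the blocks of the characteristic matrix are bounded operators in $u^{-1}\partial_\tau$. So the exponential components and $W=\sum_aZ_a$ have bounded norm. Up to a bounded error, $W$ satisfies a monic equation in $\partial_\tau$ with bounded coefficients. Lemma \ref{L:schwarz}, applied to this $W$, bounds its derivatives, and hence bounds each $\|Z_a\|$.

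Put $x_i=Z_i(E)/Z(E)$, $\mu=\partial_\tau Z(E)/Z(E)$ and $\psi=\sum(\Im x_i)^2$. Then $x_i'=(\mu_i-\mu)x_i+O(1/u)$. At most one $\mu_i$ is close to $\mu$, and $\sum\Im x_i=0$. Therefore
\[
\Delta\psi=2\sum|x_i'|^2\ge c\psi-C|u|^{-2}.
\]
Apply Lemma \ref{L:comp} on the disc of radius $x/2$ about $\tau_0$, where $x=\Re\tau_0$. Take
\[
\beta=Ce^{-x/r}+C\exp\Bigl(c'\bigl(\sqrt{1+|\tau-\tau_0|^2}-x/2\bigr)\Bigr)
\]
with $c'$ small. We get $\psi\le Ce^{-cx}$ for all semistable objects.

Along our ray, the charges of classes in $v(\cD_0)$ are asymptotic to combinations of the $\hat f_a$. So for semistable $E\in\cD_0$, the exponential components $x_i$ are smaller than a high power of $1/|u|$. It follows that $\Im\mu=O(e^{-c\Re\tau})$. By (S1), there is a point $\tau_1$ of the ray beyond which all phases on $\cD_0$ change by less than $0.1$.

Fix $F\in\cD_0$ and a phase $\phi$. Let $F'$ be the truncation of $F$ to $(\phi-0.2,\phi+0.2]$ at $\tau_1$. At any later point, $F$ and $F'$ have the same HN factors in $(\phi-0.1,\phi+0.1]$. All later stable factors of $F'$ have $\tau_1$-phases within $0.4$ of $\phi$. So their total $\tau_1$-mass is at most $C|Z_{\tau_1}(F')|$. By the support property, the stable factors of $F$ along the ray have only finitely many classes.

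Each of these classes has $Z\sim Ce^{-a\tau}$ for some $a$ and some $C\neq0$. So the phases of $F$ cluster at finitely many limits. The truncations of $F$ between consecutive limits are eventually constant, and they give the required filtration.

Finally, a limit semistable $E\in\cD_0$ has $m(E)\sim|Z(E)|$ and $Z(E)\sim C_Eu^{-ra}$. On the exceptional factors we have \eqref{E:barnes}. These formulas give the second condition for quasi-convergence and the stated exponents.
\end{proof}

\subsection{Epilogue: remaining cases}
When two degrees have a common factor, \eqref{E:qde} has logarithmic formal solutions. The phases on $\cD_0$ then need not be uniformly Cauchy, as already happens at the large volume limit of a curve. So the last proof does not apply.

For other Fano varieties, Theorem \ref{T:stokes} shows that a lift near $w=0$ with rational Stokes filtration already forces a decomposition. The open problem is to construct the lift. For Grassmannians, our method would need a version of Proposition \ref{P:P1} for projective bundles of higher rank.

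\end{document}
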